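\documentclass[12pt]{article}

\usepackage{latexsym,amssymb,amsmath}
\usepackage[T1]{fontenc}
\newcommand{\z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathcal V}
\newcommand{\0}{\mathbf 0}
\newtheorem{lem}{Lemma}[section]
\newtheorem{co}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{qu}[lem]{Question}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.}}{\hspace*{\fill}$\Box$\medskip}

\begin{document}
\title{Acylindrically Hyperbolic Quotients\\ in Every Deficiency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely presented group has an acylindrically hyperbolic
quotient, and hence is SQ-universal, whenever its first Betti number plus twice
its deficiency is at least 6. This includes all groups of deficiency at least 2
and applies equally when the deficiency is zero or negative. The same conclusion
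holds for every finitely presented group with first Betti number at least 4 and
non-trivial Alexander polynomial. The proof makes the group act on a CAT(0) cube
complex built from the curves at infinity of an algebraic surface of characters.
We give applications to Poincar\'e duality groups and to 4-manifolds.
\end{abstract}

\section{Introduction}

A group is SQ-universal if each countable group embeds in one of its quotients,
and it is acylindrically hyperbolic \cite{os} if it admits a non-elementary
acylindrical action on a hyperbolic space. An acylindrically hyperbolic quotient
of a group $G$ tells us a good deal about $G$ itself. It follows that $G$ is
SQ-universal and contains non-abelian free subgroups \cite{dgo}, that $G$ is not
boundedly generated and has infinite dimensional second bounded cohomology
\cite{os}, and that $G$ acts highly transitively on an infinite set \cite{ho}. A
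large group, meaning one with a finite index subgroup that maps onto a
non-abelian free group, virtually has such a quotient. We can therefore view
this property as a relative of largeness which asks for no finite covers.

The model for deducing that a group is big by counting generators and relators
is the theorem of B.\,Baumslag and Pride \cite{bp} that deficiency at least 2
implies largeness. Osin \cite{os2} showed that these groups are also
acylindrically hyperbolic. Building on work of Howie \cite{how}, Button
\cite{but} proved that a finitely presented group is large if one of its
Alexander polynomials vanishes, and used this to find many large groups of
deficiency 1. See \cite{kob} for a reformulation of his criterion and
\cite{but2} for further results in positive deficiency. Much more is now known
for 1 relator groups: the hyperbolic ones are virtually special \cite{oai}, and
P.\,M.\,Neumann's conjecture on their SQ-universality is settled in \cite{sq}.

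When the deficiency is zero or negative, counting relators no longer forces any
Alexander polynomial to vanish, and the bound on the deficiency of finite index
subgroups gets worse as the index grows. Finite groups show that some further
hypothesis is needed, and the natural one is that the first Betti number
$\beta_1(G)$ should be big. The Golod-Shafarevich inequality then applies, so the
pro-$p$ completions contain non-abelian free pro-$p$ groups \cite{zel}, but this
is a statement about the completions. The earlier work closest to ours is that
of Bieri and Strebel \cite{bs}. Together with \cite{bg}, it shows that a finitely
presented group whose Alexander module has big enough Krull dimension is a
non-ascending HNN extension, and so contains a non-abelian free subgroup. Such a
splitting does not by itself give an acylindrically hyperbolic quotient, as the
Baumslag-Solitar group $BS(2,3)$ has none.

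Our main result, Theorem \ref{main}, is that a finitely presented group $G$ has
an acylindrically hyperbolic quotient whenever
\[\beta_1(G)+2\,def(G)\geq 6,\]
and more generally whenever $3\beta_1(G)-2\beta_2(G)\geq 6$. The inequality is
automatic in deficiency at least 2. In deficiency zero it asks for
$\beta_1(G)\geq 6$, and every further relator is paid for by two more units of
first Betti number. Nothing is assumed about the form of the relators. We know of
no earlier result that obtains SQ-universality from the Betti numbers alone
outside the range $\beta_1-\beta_2\geq 2$. We also show in Corollary \ref{alex}
that if $\beta_1(G)\geq 4$ then the same conclusion holds as soon as the
multivariable Alexander polynomial is not a unit. We do not prove that these
groups are large, which we leave as Question \ref{qn}.

In Section 2 we state the criterion behind these results. It asks for an
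algebraic surface of characters at which the Alexander matrix drops rank, such
that the same happens on a translate of the inverse surface. Each curve at
infinity of the surface then gives a pair of opposite valuations. The use of one
such pair to split a finitely presented group comes from \cite{bs}, and the
passage from points at infinity to trees is familiar from \cite{cush}. What is
new here is that we use all of the curves at once, along with the points where
they meet. In Section 3 we assemble them into a cube complex with finite vertex
stabilisers, in the spirit of Guirardel's core \cite{gui}. In Section 4 we show
that each point where two curves meet ties the two corresponding trees together.
The boundary of an affine surface is connected, so a single tree has a segment
with finite stabiliser, and a theorem of Minasyan and Osin \cite{mo} applies.

Section 5 verifies the criterion under the numerical hypotheses above. In
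Section 6 we use Poincar\'e duality to do better for $PD_3$ groups, where the
resulting bound $\beta_1\geq 4$ is sharp, and for closed 4-manifolds of
non-positive Euler characteristic.

\section{Characters and Valuations}

Let $G=\langle x_1,\ldots ,x_n\,|\,r_1,\ldots ,r_m\rangle$ have commutator
subgroup $G'$ and free abelianisation $ab(G)\cong\z^b$, so that $b=\beta_1(G)$.
The Alexander matrix $A$ is the $m\times n$ matrix over $\z[ab(G)]$ whose entries
are the images of the Fox derivatives $\partial r_i/\partial x_j$. Its columns
satisfy
\begin{equation}\label{fox}
\sum_j A_{ij}(x_j-1)=0 .
\end{equation}
Suppose that $K$ is a field and $\rho:G\rightarrow K^*$ is a homomorphism
factoring through $ab(G)$. A cocycle for $\rho$ is a map $c:G\rightarrow K$ with
$c(gh)=c(g)+\rho(g)c(h)$, and evaluation on the generators identifies the space
of cocycles with the null space of $\rho(A)$.

Given a prime $p$, let $k$ be the algebraic closure of $\mathbb F_p$ and let
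$\T=\mathrm{Hom}(ab(G),k^*)$, which is an algebraic torus of dimension $b$. We
put
\[V_p(G)=\{\rho\in\T:\ \mathrm{rank}\,\rho(A)\leq n-2\}.\]
This is the closed set of characters having two independent cocycles, so it does
not depend on the presentation. A character $\rho\neq 1$ lies in it exactly when
$H^1(G;k_\rho)\neq 0$. Our criterion is as follows.

\begin{thm}\label{crit}
Let $G$ be finitely presented. Suppose that for some prime $p$ there are a closed
irreducible surface $S\subseteq\T$ and a point $z\in\T$ such that both $S$ and
$zS^{-1}$ are contained in $V_p(G)$. Then $G$ has an acylindrically hyperbolic
quotient, which acts on a finite dimensional CAT(0) cube complex with finite
vertex stabilisers.
\end{thm}

Note: finite generation would not be enough, because the free metabelian group of
rank 2 has two independent cocycles for every character.

The proof occupies this section and the next two, where we keep the following
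notation. Choose a finite field $F\subseteq k$ over which $S$ and $z$ are
defined. Let $R$ be the coordinate ring of $S$ over $k$ and $R_0$ its coordinate
ring over $F$, so that $R=R_0\otimes_Fk$. We have two homomorphisms
$\rho,\rho':G\rightarrow R_0^*$. Here $\rho(g)$ is the function $y\mapsto y(g)$
on $S$, and $\rho'(g)=z(g)\rho(g)^{-1}$. If $v$ is a discrete valuation on the
function field of $S$ which is trivial on $k$, we write
\[\chi_v(g)=v(\rho(g))=-v(\rho'(g)).\]
This is a homomorphism from $G$ to $\z$.

\begin{lem}\label{val}
There is a finite connected graph whose vertex set $\V$ consists of such
valuations and which has these properties:\\
(i) For each integer $N$, only finitely many $f\in R_0$ have $v(f)\geq -N$ for
all $v\in\V$.\\
(ii) Each $\chi_v$ for $v\in\V$ is non-zero.\\
(iii) If $v$ and $w$ are adjacent then $R$ embeds as a $k$-algebra in
$k[[\xi,\eta]][\xi^{-1},\eta^{-1}]$ in such a way that $v(f)$ and $w(f)$ are the
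least exponents of $\xi$ and of $\eta$ occurring in $f$. Moreover there is
$\tau\in G$ with $\rho(\tau)=\xi^{-\alpha}\eta^{-\beta}u$, where $\alpha,\beta>0$
and $u$ is a unit of $k[[\xi,\eta]]$.
\end{lem}
\begin{proof}
Embed $S$ as a closed subset of affine $2b$-space, using as coordinates the
images under $\rho$ of a basis of $ab(G)$ and their inverses. Let $\overline S$
be its projective closure. By resolution of singularities for surfaces \cite{lip}
and for curves on them (\cite{har} V.3.9), there is a birational morphism from a
smooth projective surface $\Sigma$ to $\overline S$ such that the preimage $D$ of
the hyperplane at infinity is a divisor with simple normal crossings. We let $\V$
consist of the orders of vanishing $v$ along the components $D_v$ of $D$, and we
join $v\neq w$ when $D_v$ meets $D_w$.

The preimage of the hyperplane in the normalisation of $\overline S$ supports an
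ample divisor, so it is connected by \cite{har} III.7.9. The map from $\Sigma$ to
this normalisation has connected fibres by \cite{har} III.11.4. Thus $D$ is
connected, and so is our graph.

Elements of $R$ are regular away from $D$. Those with $v(f)\geq -N$ for all $v$
are therefore sections of a line bundle on $\Sigma$, and they form a finite
dimensional space over $k$. As $R=R_0\otimes_Fk$, those lying in $R_0$ form a
finite dimensional space over $F$, which proves (i).

Now take any point $P\in D$. Its image in $\overline S$ has homogeneous
coordinates with $X_0=0$ and $X_j\neq 0$ for some $j\geq 1$. The function
$X_0/X_j$ is regular near $P$ and vanishes along $D$ there, and its inverse is
$\rho(\tau)$ for some $\tau\in G$. Hence $\chi_v(\tau)<0$ for every component
$D_v$ through $P$, which gives (ii). For (iii) we take $P\in D_v\cap D_w$, let
$\xi,\eta$ be local equations for $D_v,D_w$ at $P$, and expand functions in the
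completed local ring. Since $\rho(\tau)$ has no zeros or poles away from $D$, it
has the stated form.
\end{proof}

By (ii) we can fix an element $t\in G$ with $\chi_v(t)\neq 0$ for every $v\in\V$.
We may assume that $t$ is one of the generators in our presentation.

\begin{lem}\label{coc}
There are cocycles $c,c':G\rightarrow R_0$, for $\rho$ and $\rho'$ respectively,
with $c(t)=c'(t)=0$, and there is $g_0\in G'$ with $c(g_0)\neq 0$ and
$c'(g_0)\neq 0$.
\end{lem}
\begin{proof}
The inclusions $S\subseteq V_p(G)$ and $zS^{-1}\subseteq V_p(G)$ say that
$\rho(A)$ and $\rho'(A)$ have rank at most $n-2$ over the field of fractions of
$R_0$. So each of $\rho,\rho'$ has a non-zero cocycle which vanishes on $t$, and
after clearing denominators it takes values in $R_0$.

If $c$ vanished on $G'$ then we would have $c(tg)=c(gt)$ for all $g$, that is
$\rho(t)c(g)=c(g)$. This is impossible because $\rho(t)\neq 1$ and $c\neq 0$. The
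same argument applies to $c'$. Thus $c$ and $c'$ restrict to non-zero
homomorphisms on $G'$, and $G'$ is not the union of their two kernels.
\end{proof}

We let $G$ act on $\Omega=R\times R$ by
\[g(f,f')=(\rho(g)f+c(g),\ \rho'(g)f'+c'(g)).\]
Writing $\0=(0,0)$, we have $g\0=(c(g),c'(g))$ and $t\0=\0$.

\section{A Cube Complex}

Let $N$ be a positive integer, to be chosen in Proposition \ref{lift}. For
$v\in\V$ we define $H_v$ to be the quotient of $\Omega\times\R$ in which
$((f_1,f_1'),h)$ is identified with $((f_2,f_2'),h)$ when
\begin{equation}\label{glue}
v(f_1-f_2)\geq h-N\qquad\mbox{and}\qquad v(f_1'-f_2')\geq -h-N .
\end{equation}
We write $[a,h]_v$ for the class of $(a,h)$ and call $h$ its height. Since $v$
takes integer values, condition (\ref{glue}) holds at a height strictly between
the integers $j$ and $j+1$ if and only if it holds at both $j$ and $j+1$. Thus
$H_v$ is a simplicial graph with its vertices at integer heights. It is the union
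of the lines $L_v(a)=\{[a,h]_v:h\in\R\}$ for $a\in\Omega$. (It is a horocyclic
product of two trees, as in \cite{bnw}.) The element $g$ adds $\chi_v(g)$ to the
first valuation in (\ref{glue}) and subtracts it from the second, so $G$ acts on
$H_v$ by
\[g[a,h]_v=[ga,h+\chi_v(g)]_v .\]

The product $Y=\prod_{v\in\V}H_v$ is a finite dimensional cube complex. For each
$a\in\Omega$ it contains the flat $E(a)=\prod_vL_v(a)$, which is a copy of
$\R^\V$. We denote the points of this flat by $[a,h]$ for $h\in\R^\V$, and we put
$\chi=(\chi_v)_{v\in\V}$, so that $g[a,h]=[ga,h+\chi(g)]$.

Now let $X$ be the set of points $(y_v)\in Y$ such that for every pair $v,w\in\V$
there is $a\in\Omega$, depending on the pair, with $y_v\in L_v(a)$ and
$y_w\in L_w(a)$. This is a $G$-invariant subcomplex containing every flat $E(a)$.

\begin{lem}\label{npc}
The cube complex $X$ is non-positively curved. For each vertex $y$ of $X$, the
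elements of $G$ that fix $y$ induce only finitely many automorphisms of $X$.
\end{lem}
\begin{proof}
By Gromov's criterion (\cite{bh} II.5.20) we must show that links are flag
complexes. They are simplicial because the links in $Y$ are. Take edges of $X$ at
a vertex which pairwise span squares of $X$. They lie in different coordinate
directions, so they span a cube of $Y$. The projection of this cube to any two
coordinates is also the projection of one of the given squares or edges.
Membership of $X$ is tested on two coordinates at a time, so the cube is in $X$.

Next let $y$ have coordinates $[(f_v,f_v'),j_v]_v$ and suppose that $gy=y$. Then
$\chi_v(g)=0$ for all $v$, so $v(\rho(g))=v(\rho'(g))=0$. By (\ref{glue}) we have
$v(\rho(g)f_v+c(g)-f_v)\geq j_v-N$, and hence
\[v(c(g))\geq\min\{j_v-N,\ v(f_v)\}.\]
There is a similar bound for $c'(g)$. By Lemma \ref{val} (i) there are only
finitely many possibilities for $\rho(g),\rho'(g),c(g)$ and $c'(g)$, and these
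determine the action of $g$ on $X$.
\end{proof}

So far $G$ acts through a metabelian quotient. We now use finite presentability
to lift the action. Let $E=E(\0)$, let $o=[\0,0]$, and let $\widetilde X$ be the
universal cover of the component of $X$ containing $o$. By Lemma \ref{npc} this
is a finite dimensional CAT(0) cube complex.

\begin{prop}\label{lift}
If $N$ is big enough then $G$ preserves this component and the action lifts to an
action of $G$ on $\widetilde X$, in which $t$ preserves a lift $\widetilde E$ of
$E$. The image $\Lambda$ of $G$ in $\mathrm{Aut}(\widetilde X)$ has finite vertex
stabilisers.
\end{prop}
\begin{proof}
We construct an equivariant map $\phi$ from the Cayley 2-complex $C$ of our
presentation to $X$. Observe from (\ref{glue}) that, given finitely many
$a\in\Omega$ and a bounded set of $h\in\R^\V$, we have $[a,h]=[\0,h]$ for all of
them once $N$ is big enough.

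Send the vertex $g$ to $go$. For a generator $x$, send the edge from $g$ to $gx$
to the path
\[\theta\mapsto g[\0,\theta\chi(x)]=[g\0,\chi(g)+\theta\chi(x)],
\qquad 0\leq\theta\leq 1 .\]
By our observation we can take $N$ so big that $[\0,\chi(x)]=[x\0,\chi(x)]=xo$
for each generator $x$, so these paths have the correct endpoints. The $m$
relator loops based at the identity involve only finitely many edges. Thus for
big $N$ their images all lie in $E$, which is contractible. We can therefore
extend $\phi$ over these $m$ discs, and then over all of $C$ by equivariance.

As $C$ is connected, $G$ preserves the component containing $o$. As $C$ is simply
connected, $\phi$ lifts to $\widetilde\phi:C\rightarrow\widetilde X$. Each
$g\in G$ then has a unique lift $\widetilde g$ to $\widetilde X$ satisfying
$\widetilde g\,\widetilde\phi=\widetilde\phi\,g$, and uniqueness shows that this
defines an action. Let $\widetilde E$ be the lift of $E$ through
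$\widetilde\phi(1)$. We have $tE=E$ and the edge from $1$ to $t$ is mapped into
$E$, so $t\widetilde E=\widetilde E$. Finally a lift which fixes a given vertex
of $\widetilde X$ is determined by the automorphism of $X$ that it covers. Hence
vertex stabilisers in $\Lambda$ are finite by Lemma \ref{npc}.
\end{proof}

From now on $N$ is fixed. Each $\chi_v$ records a change in height, so it factors
through $\Lambda$.

\section{Trees and Acylindrical Hyperbolicity}

We use the standard properties of hyperplanes from \cite{sag}. A hyperplane of
$\widetilde X$ is transverse to one coordinate direction $v\in\V$, which we call
its type, and its $H_v$ coordinate is constant and equal to the midpoint of an
edge. Distinct hyperplanes of type $v$ are disjoint and each of them separates
$\widetilde X$ into two components, so they are the edges of a dual tree $T_v$.
The group $\Lambda$ acts on $T_v$, and the $H_v$ coordinate factors as a
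composition of equivariant maps
\[\widetilde X\stackrel{\pi_v}{\longrightarrow}T_v\longrightarrow H_v .\]
In particular $T_v$ has a height function, which $g$ shifts by $\chi_v(g)$. The
combinatorial distance between two vertices of $\widetilde X$ is the sum of the
distances between their images in the trees $T_v$.

The image $\ell_v=\pi_v(\widetilde E)$ is a line which maps isomorphically to
$L_v(\0)$. As $t$ translates it by $\chi_v(t)\neq 0$, it is the axis of $t$.
Hence $T_v$ has a unique minimal invariant subtree $M_v$, and this contains every
translate of $\ell_v$. We say that a subgroup is elliptic on a tree if it fixes a
vertex, and we write $\mathrm{Fix}(I)$ for the pointwise stabiliser in $\Lambda$
of a segment $I$.

\begin{lem}\label{tree}
(i) The group $\Lambda$ is not virtually cyclic and fixes no end of $M_v$. Every
segment of $M_v$ lies on the axis of a hyperbolic element.\\
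(ii) A subgroup of $\Lambda$ which is elliptic on $T_v$ for all $v\in\V$ is
finite.
\end{lem}
\begin{proof}
(i) The lines $\ell_v$ and $g_0\ell_v$ map to $L_v(\0)$ and $L_v(g_0\0)$. Since
$c(g_0)$ and $c'(g_0)$ are both non-zero, (\ref{glue}) shows that these two lines
can only meet in a bounded range of heights. Thus $t$ and $g_0tg_0^{-1}$ are
hyperbolic elements whose axes have no common end. So $\Lambda$ contains a
non-abelian free group, fixes no end, and acts irreducibly. In a minimal
irreducible action on a tree every segment is contained in an axis, by \cite{pau}
Lemma 4.3.

(ii) Such a subgroup has bounded orbits in $\widetilde X$, so it fixes a point
(\cite{bh} II.2.8) and hence preserves a cube. It preserves all the heights, so it
fixes the lowest vertex of this cube. Now apply Proposition \ref{lift}.
\end{proof}

The next lemma is the heart of the proof, and it is where we need a surface
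rather than a curve. It is a version, for one pair of types, of the strong
separation of hyperplanes used in \cite{cs}.

\begin{lem}\label{block}
If $v$ and $w$ are adjacent in $\V$ then there are two edges $J,J'$ of $M_v$ such
that, as hyperplanes of $\widetilde X$, they are not both crossed by any
hyperplane of type $w$. Consequently there is a segment $I$ of $M_v$ such that
$\mathrm{Fix}(I)$ is elliptic on $T_w$.
\end{lem}
\begin{proof}
Take the expansion in $\xi,\eta$ and the element $\tau$ from Lemma \ref{val}
(iii). For non-zero $f\in R$, let $\nu(f)\in\z^2$ be the lexicographically least
pair $(i,j)$ such that $\xi^i\eta^j$ occurs in $f$. Then $\nu$ takes products to
sums, and $\nu(\rho(\tau))=-(\alpha,\beta)=-\nu(\rho'(\tau))$.

For $r\geq 1$ consider the element $g=g_0\tau^rg_0\tau^{-r}$ of $G'$. We have
$g\0=(f,f')$, where
\[f=(1+\rho(\tau)^r)\,c(g_0)\qquad\mbox{and}\qquad
f'=(1+\rho'(\tau)^r)\,c'(g_0).\]
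Therefore $\nu(f)=\nu(c(g_0))-r(\alpha,\beta)$, whereas $\nu(f')=\nu(c'(g_0))$.
Write $\nu(f)=(i,j)$ and $\nu(f')=(i',j')$. As $\alpha,\beta>0$, we can choose $r$
so that
\begin{equation}\label{deep}
i+i'<-2N\qquad\mbox{and}\qquad j+j'<-2N .
\end{equation}
By the first inequality there is $h\in\frac12+\z$ with $i<h-N$ and $i'<-h-N$. Let
$J$ be the edge of $\ell_v$ whose midpoint has height $h$, and let $J'=gJ$. The
$H_v$ coordinates of these two hyperplanes are $[\0,h]_v$ and $[(f,f'),h]_v$.

Suppose that a hyperplane of type $w$ crosses both of them, and let its $H_w$
coordinate have height $h'$. Project a point of each intersection to $X$. The
definition of $X$ gives $a_1=(f_1,f_1')$ and $a_2=(f_2,f_2')$ in $\Omega$ with
\[[a_1,h]_v=[\0,h]_v,\qquad [a_2,h]_v=[(f,f'),h]_v,\qquad
[a_1,h']_w=[a_2,h']_w .\]
Now
\[f=f_1+(f-f_2)+(f_2-f_1).\]
By (\ref{glue}), the first two terms on the right have $v\geq h-N>i$, so neither
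contains the monomial $\xi^i\eta^j$. This monomial occurs in $f$, so it must occur
in $f_2-f_1$. Hence
\[j\geq w(f_2-f_1)\geq h'-N .\]
In the same way $f_1'$ and $f'-f_2'$ have $v\geq -h-N>i'$, and we find that
$j'\geq w(f_2'-f_1')\geq -h'-N$. Adding gives $j+j'\geq -2N$, contrary to
(\ref{deep}).

For the last statement let $I$ be a segment containing the edges $J$ and $J'$. The
image under $\pi_w$ of the hyperplane $J$ is a subtree of $T_w$, whose edges are
the hyperplanes of type $w$ that cross $J$, and likewise for $J'$. These two
subtrees have no edge in common and both are preserved by $\mathrm{Fix}(I)$. Thus
$\mathrm{Fix}(I)$ fixes the unique vertex of the first that is nearest to the
second.
\end{proof}

To pass this information along the graph $\V$ we need to improve a fixed vertex to
a fixed segment.

\begin{lem}\label{pass}
Let $v,w\in\V$, possibly equal, and let $I$ be a segment of $M_v$ such that
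$\mathrm{Fix}(I)$ is elliptic on $T_w$. For any segment $I'$ of $M_w$ there is a
segment $I^*$ of $M_v$, containing a translate of $I$, such that
$\mathrm{Fix}(I^*)$ fixes a translate of $I'$ pointwise.
\end{lem}
\begin{proof}
Since $I$ lies on an axis, there are disjoint translates $I_1,I_2$ of $I$
contained in a common segment $\widehat I$ of $M_v$. Let $d$ be the length of
$\widehat I$, and let $y_i$ be a vertex of $T_w$ fixed by $\mathrm{Fix}(I_i)$.
Take $\lambda\in\Lambda$ which is hyperbolic on $T_w$ with $I'$ on its axis. Put
$s=0$ if $\chi_v(\lambda)\neq 0$ and $s=d+1$ otherwise, and consider
$\kappa=t^s\lambda^r$ for large $r$.

We have $|\chi_v(\kappa)|>d$, so $\widehat I$ and $\kappa\widehat I$ are disjoint,
as they have no heights in common. The bridge between them meets each in a single
point, so it misses some $I_i$ and some $\kappa I_j$. Then $I_i$ and $\kappa I_j$
lie in a common segment $I^*$ which runs across the bridge.

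The group $\mathrm{Fix}(I^*)$ fixes $y_i$ and $\kappa y_j$, so it fixes the
geodesic between them, which is $t^s[t^{-s}y_i,\lambda^ry_j]$. If $r$ is large
enough then for all four choices of $i$ and $j$ the geodesic
$[t^{-s}y_i,\lambda^ry_j]$ contains $\lambda^{\lfloor r/2\rfloor}I'$, so we are
done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Fix $v\in\V$. Choose a segment $I$ of $M_v$ for which the set $W$ of those
$w\in\V$ with $\mathrm{Fix}(I)$ elliptic on $T_w$ is as big as possible. Certainly
$v\in W$. If $W\neq\V$ then, as the graph is connected, some $u\notin W$ is
adjacent to some $w\in W$. Lemma \ref{block} gives a segment $I'$ of $M_w$ with
$\mathrm{Fix}(I')$ elliptic on $T_u$. Take $I^*$ as in Lemma \ref{pass}. Then
$\mathrm{Fix}(I^*)$ lies in a conjugate of $\mathrm{Fix}(I)$ and in a conjugate of
$\mathrm{Fix}(I')$. So it is elliptic on $T_u$ as well as on all the trees indexed
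by $W$, contradicting our choice. Hence $W=\V$, and $\mathrm{Fix}(I)$ is finite by
Lemma \ref{tree} (ii).

We now quote \cite{mo} Theorem 2.1: if a group acts minimally on a simplicial tree
without fixing an end, and some pair of vertices has finite pointwise stabiliser,
then the group is virtually cyclic or acylindrically hyperbolic. By Lemma
\ref{tree} (i), applied to the action on $M_v$, the quotient $\Lambda$ of $G$ is
acylindrically hyperbolic. Its action on $\widetilde X$ has finite vertex
stabilisers by Proposition \ref{lift}.
\end{proof}

\section{Groups of Arbitrary Deficiency}

The symmetry required in Theorem \ref{crit} comes for free once $V_p(G)$ is big
enough.

\begin{co}\label{dim}
If $G$ is finitely presented and $2\dim V_p(G)\geq\beta_1(G)+2$ for some prime $p$
then $G$ has an acylindrically hyperbolic quotient.
\end{co}
\begin{proof}
Let $Z$ be an irreducible component of $V_p(G)$ of maximal dimension $d$. Take
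$y\in Z$ and put $z=y^2$, so that $Z\cap zZ^{-1}$ contains $y$. As $\T$ is smooth
of dimension $b$, every component of this intersection has dimension at least
$2d-b\geq 2$. Hence it contains a closed irreducible surface $S$. Both $S$ and
$zS^{-1}$ lie in $Z$, so Theorem \ref{crit} applies.
\end{proof}

The multivariable Alexander polynomial $\Delta_G\in\z[ab(G)]$ is the highest
common factor of the $(n-1)\times(n-1)$ minors of $A$. Whereas the largeness
criterion in \cite{but} needs an Alexander polynomial to be zero, here we only
need it to be non-trivial.

\begin{co}\label{alex}
If $G$ is finitely presented, $\beta_1(G)\geq 4$ and $\Delta_G$ is not a unit of
$\z[ab(G)]$ then $G$ has an acylindrically hyperbolic quotient.
\end{co}
\begin{proof}
There is a prime $p$ modulo which $\Delta_G$ is either zero or has at least two
terms. Its zero set in $\T$ then has dimension at least $b-1$ and is contained in
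$V_p(G)$. Now $2(b-1)\geq b+2$.
\end{proof}

To estimate $\dim V_p(G)$ in general we use two facts about an $m\times n$ matrix
over a Noetherian ring, where $I_s$ denotes the ideal of its $s\times s$ minors.
First, if $m\geq n$ then every minimal prime over $I_n$ has height at most
$m-n+1$, by \cite{en}. Second, if $s\leq\min\{m,n\}$, the ideal $I_s$ is proper
and $I_{s+1}=0$, then $I_s$ has height at most $m+n-2s+1$, by \cite{bru}.

\begin{prop}\label{codim}
Let $G$ be finitely presented, let $b=\beta_1(G)$ and put
$e=\max\{\beta_2(G)-b+2,\ 0\}$. If $b\geq e+2$ then $\dim V_p(G)\geq b-e$ for all
but finitely many primes $p$.
\end{prop}
\begin{proof}
The groups $H_1(G;\z)$ and $H_2(G;\z)$ are finitely generated, and we take any $p$
for which they have no $p$-torsion. Then $H_i(G;k)$ has dimension $\beta_i(G)$ for
$i=1,2$. At the trivial character $A$ has rank $n-b\leq n-2$, so $1\in V_p(G)$.

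Let $\mathcal O$ be the local ring of $\T$ at 1. Extend the chain complex of the
Cayley 2-complex to a free resolution of $\z$ over $\z G$ and tensor it with
$\mathcal O$. The map $\mathcal O^m\rightarrow\mathcal O^n$ given by $A$ factors
through the cokernel $B$ of the third boundary map, and $B\otimes_{\mathcal O}k$
has dimension
\[m'=\beta_2(G)+(n-b).\]
By Nakayama's lemma some $m'$ of the rows of $A$ generate all of its rows over
$\mathcal O$. Let $A'$ be the $m'\times n$ matrix that they form. On some open
neighbourhood $U$ of 1 in $\T$, the set $V_p(G)$ is the locus where $A'$ has rank
at most $n-2$.

If $e=0$ then $m'\leq n-2$, so $V_p(G)$ contains $U$ and equals $\T$. Otherwise
$m'=n-2+e$. By (\ref{fox}) we have $I_n(A')=0$, so the second fact shows that
$I_{n-1}(A')$ has height at most $e+1<b$ in $\mathcal O$. Thus $V_p(G)\cap U$
contains a character $\sigma\neq 1$. Choose $j$ with $\sigma(x_j)\neq 1$. Near
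$\sigma$, equation (\ref{fox}) expresses the $j$th column of $A'$ in terms of the
others, so there $V_p(G)$ is cut out by the maximal minors of an $m'\times(n-1)$
matrix. By the first fact, its components through $\sigma$ have codimension at
most $m'-(n-1)+1=e$.
\end{proof}

We can now prove our main result.

\begin{thm}\label{main}
Let $G$ be a finitely presented group with $3\beta_1(G)-2\beta_2(G)\geq 6$, which
holds in particular if $\beta_1(G)+2\,def(G)\geq 6$. Then $G$ has an
acylindrically hyperbolic quotient. Hence $G$ is SQ-universal, as is any group
containing $G$ with finite index.
\end{thm}
\begin{proof}
The second inequality implies the first because
$def(G)\leq\beta_1(G)-\beta_2(G)$. The first gives $b\geq 2$ and
$2(\beta_2(G)-b+2)\leq b-2$, so $2e\leq b-2$ in the notation of Proposition
\ref{codim}. That proposition therefore applies, and for a suitable prime we have
$2\dim V_p(G)\geq 2(b-e)\geq b+2$. Now use Corollary \ref{dim}. Acylindrically
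hyperbolic groups are SQ-universal by \cite{dgo}. This property passes to any
group mapping onto them, and to finite index supergroups by \cite{pmn}.
\end{proof}

Note: the group $\z^b$ has deficiency $b-b(b-1)/2$, so the first Betti number
required must tend to infinity as the deficiency decreases. In deficiency zero,
$\z^3$ and Theorem \ref{main} show that the least bound which works is 4, 5 or 6.
We do not know its exact value, nor whether our linear bound has the right order
of growth. Our quotient is constructed without producing any new finite index
subgroups, so we are also left with the following.

\begin{qu}\label{qn}
Is every finitely presented group with $\beta_1(G)+2\,def(G)\geq 6$ large?
\end{qu}

\section{Poincar\'e Duality}

In low dimensions duality relates $V_p(G)$ to its inverse, and this allows us to
go beyond Theorem \ref{main}. We write $h^i(\sigma)$ for the dimension of the
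$i$th cohomology with coefficients in $k_\sigma$, for $\sigma\in\T$. For a finite
complex, or a group of type $FP$, the alternating sum of these numbers is
independent of $\sigma$.

\begin{thm}
A finitely presented orientable $PD_3$ group $G$ with $\beta_1(G)\geq 4$ has an
acylindrically hyperbolic quotient.
\end{thm}
\begin{proof}
We have $\beta_2(G)=\beta_1(G)$, so Proposition \ref{codim} applies with $e=2$ and
gives a prime for which $V_p(G)$ contains a closed irreducible surface $S$. If
$\sigma\neq 1$ then $h^0(\sigma)=h^3(\sigma)=0$. The Euler characteristic is zero,
so $h^1(\sigma)=h^2(\sigma)$, and this equals $h^1(\sigma^{-1})$ by duality. Hence
$S^{-1}\subseteq V_p(G)$ and we can take $z=1$ in Theorem \ref{crit}.
\end{proof}

The group $\z^3$ shows that the bound is sharp. For 3-manifold groups far more is
known through geometrisation (see \cite{mo}), but no manifold is assumed here.

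\begin{thm}
If $M$ is a closed, connected, orientable smooth 4-manifold with $\chi(M)\leq 0$
and $\beta_1(M)\geq 6$ then $G=\pi_1(M)$ has an acylindrically hyperbolic
quotient.
\end{thm}
\begin{proof}
Take any prime $p$ and put $W=V_p(G)\cup V_p(G)^{-1}$, which contains 1. By
Corollary \ref{dim} it is enough to show that $\dim W\geq b-2$, since
$2(b-2)\geq b+2$. For $\sigma\neq 1$ the cohomology of $M$ satisfies
$h^0(\sigma)=h^4(\sigma)=0$ and $h^3(\sigma)=h^1(\sigma^{-1})$, so
\[h^2(\sigma)=\chi(M)+h^1(\sigma)+h^1(\sigma^{-1}).\]
If $\chi(M)<0$ this forces $W=\T$.

If $\chi(M)=0$ then it shows that $W$ is precisely the set of characters for which
some $h^i$ is non-zero. Thus $W$ is the support of the cohomology of the cellular
cochain complex $C^*$ of $M$ with coefficients in $k[ab(G)]$. Localise at the
prime ideal of an irreducible component $Z$ of $W$. We obtain a complex of
finitely generated free modules, over a regular local ring of dimension
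$\mathrm{codim}\,Z$, whose cohomology is non-zero and of finite length. By the
acyclicity lemma of \cite{ps} and the Auslander-Buchsbaum formula, any such
complex has length at least the dimension of the ring. So
$\mathrm{codim}\,Z\leq 4<b$ and $Z$ contains a non-trivial character. There
$h^0=h^4=0$, so over our local ring $C^0\rightarrow C^1$ is split injective and
$C^3\rightarrow C^4$ is surjective. On splitting these off we are left with a
complex of length at most 2, and therefore $\mathrm{codim}\,Z\leq 2$.
\end{proof}

Here the 4-torus shows that 6 cannot be lowered to 4.

\end{document}
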